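\documentclass[reqno]{amsart}
\usepackage{natbib,amssymb,booktabs,hyperref}
\renewcommand{\cite}{\citet}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cp}{cap}

\begin{document}

\title[Relaxation of factorizations and triangulations]{Relaxation times of random minimal factorizations and triangulations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hurwitz walk on minimal factorizations of the $n$-cycle resamples two consecutive transpositions while keeping their product. We prove that its relaxation time is $n^4$, up to polylogarithmic factors. The slow observable is a coefficient of a complex polynomial whose monodromy is the factorization. The same observable shows that the flip walk on triangulations of a convex $n$-gon has relaxation time at least $n^2/(\log n)^C$. This disproves Aldous's conjecture that the order is $n^{3/2}$, and matches the known upper bound up to polylogarithmic factors.
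\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and overview of the results}
A \emph{minimal factorization} of size $n$ is a sequence $(\tau_1,\dots,\tau_{n-1})$ of transpositions of $\Z/n\Z$ whose product is the cycle $i\mapsto i+1$. By a theorem of \cite{Den}, the set $\mathfrak M_n$ of these sequences has $n^{n-2}$ elements.

Much is known about a single uniform element of $\mathfrak M_n$. Its global geometry was described by \cite{FK18} and \cite{The}, and its trajectories by \cite{FK19}; see also \cite{Bel}, and \cite{FLT} for fixed positive genus. When transpositions are drawn as chords of a disc, the factorization converges to the Brownian triangulation, which \cite{Ald94} introduced as the limit of uniform triangulations of a polygon.

The present paper is about dynamics. Each of these two families carries a classical local move which connects it: the Hurwitz move for factorizations, and the flip for triangulations. How many random moves are needed to forget the initial state? For triangulations this is a well-known problem of Aldous. For factorizations we know of no earlier estimate.

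We find that the exponent is $4$ for factorizations. For triangulations we prove a lower bound with exponent $2$, which is optimal and larger than was conjectured. The main idea is to give the discrete object a conformal structure. A local move then becomes a small surgery, and the total effect of these surgeries is controlled by a homogeneity relation.

\emph{Conventions.} Permutations are composed as functions. Reversing the sequence gives the convention of \cite{FK19}, and does not affect our results. The letters $c,C$ denote positive absolute constants which may change from line to line. For a stationary reversible chain $(X_t)$, the \emph{relaxation time} is the inverse spectral gap
\[
\sup_f\frac{\Var f}{\mathcal E(f)},\qquad
\mathcal E(f)=\tfrac12\,\E|f(X_1)-f(X_0)|^2 ,
\]
where $f$ runs over nonconstant real or, equivalently, complex functions.

\subsection{Main result: relaxation of the Hurwitz walk}
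A step of the \emph{Hurwitz walk} on $\mathfrak M_n$ chooses $k\in\{1,\dots,n-2\}$ uniformly, and replaces $(\tau_k,\tau_{k+1})$ by a uniform pair of transpositions with the same product. There are two such pairs if the factors commute, and three otherwise. We call the resulting set of factorizations a \emph{$k$-class}. It is an orbit of the $k$-th generator of the braid group.

\begin{theorem}\label{thm:hur}
For all large $n$, the relaxation time $t_n^{\rm Hur}$ of the Hurwitz walk satisfies
\[
\frac{n^4}{(\log n)^C}\le t_n^{\rm Hur}\le Cn^4\log n .
\]
\end{theorem}

For comparison, shuffling $n$ cards by adjacent transpositions has relaxation time of order $n^3$.

Here is an outline of the proof. A factorization and $n-1$ points $t_j$ of the unit circle determine a polynomial
\[
P(z)=z^n-nb\,z^{n-2}+\cdots
\]
with critical values $t_j$. The coefficient $b$ measures the elongation of the tree-like set $\{|P|\le1\}$ and its direction. It is a holomorphic function of the critical values, and it is homogeneous of the very small degree $2/n$. Green's formula then bounds its total energy by $C\,\E|b|^2/n$. Distortion estimates turn this into the lower bound.

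For the upper bound we use the same relation in reverse: a function which is not invariant under rotation must have energy at least of order $1/n$. Applying this to nested subtrees, we find that a function of small energy depends essentially only on an additive coalescent attached to the factorization. A martingale argument shows that such a function is nearly constant.

\subsection{Flips of triangulations}
Let $\mathcal T_n$ be the set of triangulations of a convex polygon with vertices $0,\dots,n$. The \emph{flip walk} removes a uniformly chosen diagonal and inserts the other diagonal of the resulting quadrilateral. Equivalently, it performs a random rotation in a binary tree.

Aldous conjectured that its relaxation time $t_n^{\rm flip}$ is of order $n^{3/2}$; see \cite{Ald94,AldOP}. The bound $\Omega(n^{3/2})$ of \cite{MRS} is the best earlier lower bound that we know. Polynomial upper bounds were proved there, and were improved by \cite{MT} and \cite{EF}. Recently, \cite{AFST} showed that the relaxation time and the mixing time of the lazy walk are at most $n^2(\log n)^C$.

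\begin{theorem}\label{thm:flip}
For all large $n$, we have $t_n^{\rm flip}\ge n^2/(\log n)^C$. In particular, Aldous's conjecture is false.
\end{theorem}

The mixing time is at least a constant multiple of the relaxation time. The upper bound just quoted, which is used nowhere else in this paper, therefore gives the following.

\begin{corollary}
The relaxation time and the total variation mixing time of the lazy flip walk are both $n^2$ up to polylogarithmic factors.
\end{corollary}

The slowdown is not due to a bottleneck. Indeed, the expansion bound of \cite{EF} shows that indicator test functions cannot give more than $Cn^{3/2}\log n$. Our proof goes through factorizations instead. Since the geometric law is compound Poisson, a uniform triangulation can be read off a random minimal factorization into cycles of random lengths, and the coefficient $b$ is again available.

\subsection{A conjecture}
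The two central estimates, Lemma~\ref{lem:flux} and Proposition~\ref{prop:poincare}, contain no logarithm. We expect the same of the final results.

\begin{conjecture}
The sequences $t_n^{\rm Hur}/n^4$ and $t_n^{\rm flip}/n^2$ are bounded away from $0$ and $\infty$.
\end{conjecture}

\section{Coding by polynomials}\label{sec:coding}

\begin{table}[htbp]
\caption{Main notation.}
\centering
\begin{tabular}{cp{9.3cm}}
\toprule
$M$ & A major, with labels $\theta_j$ and multiplicities $k_j$.\\
$H$, $h_i$, $m_i$ & Its coding path, the value $H(i)$, and the total jump in $[i,i+1)$.\\
$P$, $b$ & Its polynomial $P(z)=z^n-nb\,z^{n-2}+\cdots$.\\
$c_j$, $t_j$ & The critical points and critical values of $P$.\\
$\gamma$ & The parametrization of $\{|P|=1\}$ by $\R/n\Z$.\\
$\sigma_n^2$ & The second moment $\E|b|^2$.\\
$X\preccurlyeq Y$ & $X\le(\log n)^C\,Y$ for all large $n$.\\
\bottomrule
\end{tabular}
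\end{table}

This section places factorizations and triangulations in a common framework. The correspondence between majors and polynomials is classical; see \cite{Thu} and \cite[Chapter 5]{LZ}. Conformal realizations of large trees were studied, with other aims, by \cite{Bis} and \cite{LR}.

\subsection{Majors}
A \emph{major} of degree $n$ is a family of finite subsets of the circle $\R/n\Z$, called \emph{blocks}, with the following properties.
\begin{itemize}
\item Each block has $k+1\ge2$ points, all congruent modulo $1$. We call $k$ its \emph{multiplicity}, and the common residue its \emph{label}.
\item The labels are distinct, and the multiplicities add up to $n-1$.
\item The convex hulls of the blocks in the disc are disjoint.
\end{itemize}
The hulls cut the disc into $n$ parts, whose traces on the circle are called \emph{regions}. The length of a region is a positive integer, so every region has length $1$.

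A major is \emph{simple} if all its blocks are pairs, which we call chords. Fix labels $0<\theta_1<\dots<\theta_{n-1}<1$, and send the chord $\{u+\theta_k,v+\theta_k\}$ to $\tau_k=(u\;v)$. Going once around each region shows that $\tau_{n-1}\cdots\tau_1(i)=i-1$ for all $i$. This is a bijection from the simple majors with these labels onto $\mathfrak M_n$. It restates the description of minimal factorizations by noncrossing trees of \cite{GY02}.

Consider now any major with nonzero labels. Represent each block by the pair $(x,k)$ formed by its smallest point in $(0,n)$ and its multiplicity, and set
\[
H(y)=\sum_{(x,k):\,x\le y}k\;-\;y .
\]
Cut the range of levels crossed by a jump of size $k$ into $k$ unit intervals, called \emph{slots}. Add a root slot $[-1,0]$ at time $0$. The next statement is a continuous form of the \L ukasiewicz coding.

\begin{lemma}\label{lem:path}
The map $M\mapsto H$ is a bijection onto the paths of this form whose jump times have distinct nonzero residues modulo $1$ and which first reach $-1$ at time $n$. Regions correspond to slots. Up to endpoints, the region of a slot consists of the times at which $H$, after creating the slot, first descends to the levels in it.
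\end{lemma}

\begin{proof}
No block lies inside the block with the largest first point $x$, so this block is $\{x,x+1,\dots,x+k\}$. On the path side, the last jump $(x,k)$ is followed by a descent, with $H(x+k)=H(x-)$ and $x+k<n$. In both cases, contract $[x,x+k]$ to a point. This gives an arbitrary object of degree $n-k$, with an arbitrary point of new nonzero residue after its last jump. Induction on the number of blocks completes the proof.
\end{proof}

We call $[i,i+1)$ the \emph{window} $i$. We write $m_i$ for the sum of the jumps in it, and $h_i=H(i)=m_0+\dots+m_{i-1}-i$.

\subsection{Polynomials}
The facts on univalent functions and on the logarithmic capacity $\cp$ used below can be found in \cite{Pom}. A continuum $K$ satisfies $2\cp K\le\diam K\le4\cp K$. We shall often integrate Koebe's inequality along a path:
\begin{equation}\label{eq:koebe}
|g''(w)/g'(w)|\le4/r\quad\text{if $g$ is univalent on the disc $D(w,r)$.}
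\end{equation}

A polynomial is \emph{normalized} if it has the form $P(z)=z^n-nb\,z^{n-2}+\cdots$. Near infinity there is then a unique map
\[
\psi(\zeta)=\zeta+b/\zeta+O(\zeta^{-2})\qquad\text{with}\qquad P(\psi(\zeta))=\zeta^n .
\]
If all critical values have modulus at most $R^n$, then $\psi$ is univalent on $\{|\zeta|>R\}$. In that case $\{|P|\le R^n\}$ is a continuum of capacity $R$, and $|b|\le R^2$ by the area theorem.

Fix $\mathbf k=(k_1,\dots,k_r)$ with sum $n-1$. For $t\in\C^r$ with distinct coordinates, let $\mathcal P_{\mathbf k}(t)$ be the set of normalized polynomials having, for each $j$, a critical point $c_j$ of multiplicity $k_j$ with $P(c_j)=t_j$. By Riemann's existence theorem, these sets form a finite unramified holomorphic covering of the space of such $t$. We may therefore deform a polynomial by moving its critical values.

If $k_j=1$, then
\begin{equation}\label{eq:derivative}
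\frac{\partial b}{\partial t_j}=-\frac1{P''(c_j)} .
\end{equation}
Indeed, $\partial P/\partial t_j$ has degree at most $n-2$, equals $1$ at $c_j$, and vanishes to order $k_i$ at $c_i$ for $i\ne j$. Hence it equals $P'(z)/\big((z-c_j)P''(c_j)\big)$.

A major $M$ defines a polynomial by gluing. Collapse each block to a point. The circle becomes a tree of $n$ loops, one for each region, and $y\mapsto e^{2\pi\ii y}$ identifies each loop with the unit circle. Fill each loop with a unit disc, and attach $\{|\zeta|\ge1\}$ along the whole circle by $\zeta=e^{2\pi\ii y/n}$. The identity on the discs and $\zeta^n$ outside define a branched covering of $\C$. After uniformization with $z=\zeta+O(1/\zeta)$, it is a normalized polynomial $P$.

This is a bijection from the majors with multiplicities $k_j$ and labels $\theta_j$ onto $\mathcal P_{\mathbf k}(t)$, where $t_j=e^{2\pi\ii\theta_j}$. To invert it, put $\gamma(y)=\psi(e^{2\pi\ii y/n})$; the blocks are the sets $\gamma^{-1}(c_j)$. Translating $M$ by $s$ multiplies $b$ by $e^{4\pi\ii s/n}$.

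\begin{lemma}\label{lem:surgery}
Let $P,\widetilde P$ be normalized of degree $n$, and let $K\ne\varnothing$ be compact.
\begin{enumerate}
\item[(i)] Suppose that $g$ is injective and holomorphic on $\C\setminus K$, with $\widetilde P\circ g=P$ and $g(z)\sim z$ at infinity. Then $|b-\widetilde b|\le(\diam K)^2$.
\item[(ii)] Suppose that $K$ is a component of $P^{-1}(\overline D)$ for a disc $D$, with no critical point on $\partial K$. Let $\widetilde P$ be obtained by moving, within $D$, the values of the critical points lying in $K$. Then (i) applies, and the corresponding component $\widetilde K$ has the same capacity as $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near infinity, $g(z)=\widetilde\psi(\psi^{-1}(z))=z+(\widetilde b-b)/z+O(z^{-2})$. The area theorem, applied outside a disc of radius $\diam K$ containing $K$, gives (i).

For (ii), extend the motion to an isotopy supported in $D$. Compose $P$ with this isotopy on $K$, leave $P$ unchanged elsewhere, and uniformize. This produces the required deformation, together with a conformal map $g:\C\setminus K\to\C\setminus\widetilde K$ as in (i). Since $g(z)\sim z$, the two capacities agree.
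\end{proof}

\subsection{Two random majors}\label{ssec:models}
Let $H$ have drift $-1$ and jumps of size $k$ at rate $\lambda_k$. Condition it to first reach $-1$ at time $n$, and let $M$ be the major which it codes. We use two choices of rates:
\[
\text{model (F): }\ \lambda_k=\mathbf 1_{k=1},\qquad\qquad
\text{model (T): }\ \lambda_k=2^{-k}/k .
\]
Before conditioning, the $m_i$ are independent with mean $1$. They are Poisson in model (F). In model (T) their generating function is $1/(2-s)$, so $\P(m_i=m)=2^{-m-1}$. The conditioning event is
\begin{equation}\label{eq:luka}
h_0,\dots,h_{n-1}\ge0,\qquad h_n=-1 ,
\end{equation}
and in both models its probability is of order $n^{-3/2}$.

We need two other descriptions of this law. First, number the blocks in a uniform order and condition on $\mathbf k$. By Lemma~\ref{lem:path}, the law is then proportional to Lebesgue measure on the labels times counting measure on $\mathcal P_{\mathbf k}(t)$. It is thus translation invariant, and for $n\ge3$ we get $\E b=0$. We set
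\[
\sigma_n^2=\E|b|^2=\Var b .
\]
Second, by the strong Markov property, the regions form a Bienaym\'e--Galton--Watson tree conditioned to have $n$ vertices. In this tree, each region independently carries a Poisson process of blocks with intensity $\lambda_k\,d\theta$, and a block of multiplicity $k$ gives it $k$ children.

In model (F), the major consists of a uniform factorization $F\in\mathfrak M_n$ and of independent uniform labels.

In model (T), the sequence $(m_i)$ is uniform among those satisfying \eqref{eq:luka}. Such sequences are in classical bijection with $\mathcal T_n$, where $m_i$ counts the triangles whose smallest vertex is $i$. Thus $M$ determines a uniform triangulation $T$. Given $T$, the jumps in different windows are independent, and their law in window $i$ depends only on $m_i$.

\section{A fourth moment estimate}\label{sec:moment}

Everything in this section holds in both models. Lemma~\ref{lem:surgery} suggests that the energy of $b$ is a sum of fourth powers of diameters, which we now bound.

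For $s\in\Z/32\Z$, let $\omega_s=e^{2\pi\ii s/32}$ and $D_s=D(\omega_s,1/4)$. Every point of the unit circle is within $1/10$ of some $\omega_s$. A \emph{piece} is a component $V$ of some $P^{-1}(\overline{D_s})$, and $\deg V$ is the degree of $P$ on it. Almost surely, each piece is a closed Jordan domain containing $\deg V-1$ critical points, counted with multiplicity.

A \emph{turn} is a path which $P$ maps onto one traversal of the unit circle. The loop of a region and the image of a closed window under $\gamma$ are turns. Consider chains of at most four turns, the first containing $\gamma(i)$ and each meeting the next. Let $\Delta_i$ be the supremum of the distances from $\gamma(i)$ to the points of such chains.

\begin{proposition}\label{prop:moment}
For large $n$ we have $\sigma_n>0$ and
\[
\E\Big[\sum_V(\deg V)^4(\diam V)^4+\sum_{i=0}^{n-1}(1+m_i)\Delta_i^4\Big]\preccurlyeq\frac{\sigma_n^2}{n}.
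\]
\end{proposition}

\subsection{The homogeneity argument}
Call a simple critical point $c_j$ \emph{isolated} if $P$ has degree $2$ on the component of $P^{-1}(D(t_j,1/2))$ containing it.

\begin{lemma}\label{lem:flux}
We have $\displaystyle\E\sum_{c_j\text{ isolated}}|P''(c_j)|^{-2}\le C\sigma_n^2/n$.
\end{lemma}

\begin{proof}
It suffices to work with a fixed $\mathbf k$. Put $\Phi(t)=\sum_{P\in\mathcal P_{\mathbf k}(t)}|b|^2$. This function is plurisubharmonic where it is defined and is bounded on bounded sets, so it extends to a plurisubharmonic function on $\C^r$. Its means over tori,
\[
I(u)=\int_{[0,1]^r}\Phi(e^{u_1+2\pi\ii\theta_1},\dots,e^{u_r+2\pi\ii\theta_r})\,d\theta,
\]
therefore form a convex function of $u\in\R^r$.

Replacing $P(z)$ by $a^nP(z/a)$ multiplies $t$ by $a^n$ and $b$ by $a^2$. Hence $I(v,\dots,v)=e^{4v/n}I(0)$. Directional derivatives of a convex function are subadditive. Applied to the negative coordinate directions, this shows that the left partial derivatives satisfy
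\begin{equation}\label{eq:euler}
\sum_{j=1}^r\partial_j^-I(0)\le\frac4n\,I(0).
\end{equation}

Fix all coordinates except $t_j$ on the unit circle. Over the open unit disc $\mathbb D$ the covering is trivial, so each branch of $b$ is a bounded holomorphic function $\sum_m\beta_mt_j^m$. It extends analytically across all but finitely many boundary points. Its mean square on the circle of radius $e^v\le1$ is $\sum|\beta_m|^2e^{2mv}$, whose left derivative at $0$ is $\frac2\pi\int_{\mathbb D}|\partial b/\partial t_j|^2\,dA$. By monotone convergence,
\begin{equation}\label{eq:green}
\partial_j^-I(0)=\frac2\pi\int\!\!\int_{\mathbb D}\ \sum_{P\in\mathcal P_{\mathbf k}(t)}
\Big|\frac{\partial b}{\partial t_j}\Big|^2dA(t_j)\prod_{i\ne j}d\theta_i .
\end{equation}

Now let $|t_j|=1$ and let $c_j$ be isolated for $P$. For $7/8\le a\le1$, move $t_j$ radially to $at_j$. Call the resulting polynomial $P_a$ and its critical point $c_{j,a}$. The inverse $g_a$ of $\sqrt{P_a-at_j}$ is univalent on $\{w:|w^2+at_j-t_j|<1/2\}$, and $g_a'(0)^2=2/P_a''(c_{j,a})$. Let $K_a$ be the image under $g_a$ of
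\[
\{w:|w^2+at_j-t_j|\le1/4\}.
\]
This set is star-shaped, contains $D(0,1/3)$, and stays at a uniformly positive distance from the boundary of the domain. By Koebe's theorems, $\cp K_a$ is comparable to $|g_a'(0)|$. By Lemma~\ref{lem:surgery}(ii), $\cp K_a$ does not depend on $a$. Therefore $|P_a''(c_{j,a})|\le C|P''(c_j)|$.

The map $P\mapsto P_a$ is injective. Restrict \eqref{eq:green} to $|t_j|\ge7/8$ and use \eqref{eq:derivative} to get
\[
\partial_j^-I(0)\ge c\int_{[0,1]^r}\sum_P\mathbf 1_{\{c_j\text{ isolated}\}}|P''(c_j)|^{-2}\,d\theta .
\]
The lemma now follows from \eqref{eq:euler}.
\end{proof}

\subsection{A good event}
Let $L=\lceil(\log n)^2\rceil$. Let $\mathcal G$ be the event that
\begin{enumerate}
\item[(a)] for every $s$, each component of $P^{-1}(D(\omega_s,1/2))$ has degree at most $L$;
\item[(b)] every arc of length $L$ of $\R/n\Z$ contains a point $y$ such that $\gamma(y)$ is an isolated critical point.
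\end{enumerate}

\begin{lemma}\label{lem:good}
We have $\P(\mathcal G^c)\le n^Ce^{-cL}$.
\end{lemma}

\begin{proof}
We argue before conditioning, at the cost of a factor $Cn^{3/2}$.

Let $J$ be the intersection of $D(\omega_s,1/2)$ with the unit circle. The disc retracts onto $J$, and the retraction lifts because all critical values lie on the circle. Each region carries exactly one lift of $J$. So the degrees in (a) are the sizes of the clusters of regions joined by blocks with critical value in $J$. The cluster descending from a given region is a branching process with exponential moments and mean offspring $|J|/2\pi<1$. It has more than $L$ elements with probability at most $Ce^{-cL}$. A union bound over $s$ and over the first $n$ regions in depth-first order deals with (a).

For (b), suppose that $[i,i+3)$ contains exactly two jumps, both of size $1$, at times $x'\in i+(0.1,0.2)$ and $x\in i+(0.5,0.6)$. Their chords are $\{x',x'+2\}$ and $\{x,x+1\}$. The two regions adjacent to the second chord touch no other block except the first chord, and the two critical values are more than $1/2$ apart. Hence $\gamma(x)$ is isolated. This pattern has a fixed positive probability and occurs independently in disjoint triples of windows. A union bound concludes.
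\end{proof}

\subsection{Distortion estimates}

\begin{lemma}\label{lem:distortion}
On $\mathcal G$, we have $\displaystyle\sum_V(\diam V)^4\preccurlyeq\sum_{c_j\text{ isolated}}|P''(c_j)|^{-2}$.
\end{lemma}

\begin{proof}
For $\operatorname{Im}w<0$, put $\Psi(w)=\psi(e^{2\pi\ii w/n})$, and set $\rho(y)=|\Psi'(y-\ii)|$. Consider the branch $z(t)$ of $P^{-1}$ along the exterior ray landing at $\gamma(y)$. Up to a constant factor, $\rho(y)$ is the value of $|z'(t)|$ where $|t|=e^{2\pi}$.

Suppose that $\gamma(y)=c_j$ is isolated. With the notation of Lemma~\ref{lem:flux}, this branch is $g_1(\sqrt{t-t_j})$ near $t_j$. Apply \eqref{eq:koebe} to $g_1$ up to $|t|=5/4$, and then to the branch itself. This gives $\rho(y)\le C|P''(c_j)|^{-1/2}$.

The map $\Psi$ is univalent on every disc of diameter less than $n$ in the lower half-plane. If $|y-y'|\le2L$, join $y-\ii$ to $y'-\ii$ through depth $L$. Then \eqref{eq:koebe} gives $\rho(y)\le CL^8\rho(y')$. By (b),
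\begin{equation}\label{eq:rho}
\sum_{i=0}^{n-1}\ \max_{[i,i+1]}\rho^4\preccurlyeq\sum_{c_j\text{ isolated}}|P''(c_j)|^{-2}.
\end{equation}

Let $V$ be a piece over $\overline{D_s}$, and let $W$ be the component of $P^{-1}(D(\omega_s,1/2))$ containing it. By (a), we can choose a circle $S$ centred at $\omega_s$, of radius between $0.3$ and $0.4$, at distance at least $1/(20L)$ from the critical values of $P|_W$. One component $\Gamma$ of $P^{-1}(S)$ surrounds $V$. It covers $S$ at most $L$ times.

The circle $S$ crosses the unit circle at two points, with angles bounded away from zero. Let $t_*$ be one of them, and let $t$ lie on the half of $S$ closer to $t_*$. An inverse branch through a point of $\Gamma$ above $t$ is univalent on a disc of radius $c(|t-t_*|+1/L)$ about $t$. Indeed, such a disc either is within $1/(20L)$ of $S$ or avoids the unit circle. The same holds along the outward ray from $t_*$.

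Integrating \eqref{eq:koebe}, we find that the lift of this half of $S$ through $\gamma(y)$ has length at most $CL^C\rho(y)$. Consequently,
\[
\diam V\le\operatorname{length}\Gamma\le CL^C\sum_{y:\,\gamma(y)\in\Gamma}\rho(y),
\]
and the sum has at most $2L$ terms.

Finally, the image of a window meets at most two components $W$ for each $s$. Each of them contains at most $L$ pieces over $\overline{D_s}$. So each window is used at most $CL$ times, and \eqref{eq:rho} gives the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Lemmas~\ref{lem:flux} and~\ref{lem:distortion} give
\begin{equation}\label{eq:good}
\E\Big[\mathbf 1_{\mathcal G}\sum_V(\diam V)^4\Big]\preccurlyeq\sigma_n^2/n .
\end{equation}
There are at most $32n$ pieces, and they cover the continuum $\{|P|=1\}$, whose diameter is at least $2$. Thus $\sum_V(\diam V)^4\ge cn^{-3}$, and \eqref{eq:good} implies $\sigma_n^2\ge n^{-3}$ for large $n$. The random variable in the proposition is at most $n^C$, since all the sets involved lie in $\{|P|\le2\}$. By Lemma~\ref{lem:good}, the contribution of $\mathcal G^c$ is negligible.

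We now work on $\mathcal G$, where $\deg V\le L$. A piece meets at most $32L$ others, because its part above a convex set $\overline{D_s}\cap\overline{D_{s'}}$ has at most $L$ components. It contains at most $L$ of the points $\gamma(i)$, which are distinct preimages of $1$.

Each turn is covered by a chain of at most $33$ pieces. Hence $m_i\le33L$. Moreover, $\Delta_i^4$ is at most $C$ times the sum of $(\diam V)^4$ over the pieces joined to $\gamma(i)$ by a chain of at most $132$ pieces. A given piece occurs in this sum for at most $CL^C$ values of $i$. So the whole random variable is $\preccurlyeq\sum_V(\diam V)^4$, and \eqref{eq:good} applies.
\end{proof}

\section{The lower bounds}

In both models, the test function is the conditional expectation of $b$ given the discrete object.

\subsection{Triangulations}
We work in model (T). Orient every flip so that, for some $i<j<k<l$, it replaces the triangles $ijl$ and $jkl$ by $ijk$ and $ikl$. We say that it has \emph{type} $(i,j)$. It increases $m_i$ by one and decreases $m_j$ by one. Since it is determined by the triangle $ijl$, a triangulation has at most $m_i$ oriented flips with a given $i$.

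Before the flip, there are exactly $j-i-1$ triangles under the edge $ij$, and $ijl$ is a further triangle with smallest vertex $i$. For $i<p<j$, the triangles with smallest vertex in $[p,j)$ have all their vertices in $[p,j]$, so there are at most $j-p-1$ of them. Hence
\begin{equation}\label{eq:heights}
h_j\ge h_i,\qquad h_p\ge h_j+1\quad(i<p<j).
\end{equation}

\begin{lemma}\label{lem:local}
Let $M$ and $\widetilde M$ have the same jumps outside the windows $i$ and $j$. Assume either that $i=j$ and they code the same triangulation, or that $\widetilde T$ is obtained from $T$ by a flip of type $(i,j)$. Then $|b-\widetilde b|\le4\Delta_i^2$, where $\Delta_i$ is computed in $M$.
\end{lemma}

\begin{proof}
The two paths agree outside $(i,j+1)$. By \eqref{eq:heights}, both stay above $h_i-1$ on $[i,j+1)$.

Let $E$ be the set of times at which $H$ first descends, from time $i$ on, to the levels in $[h_i-1,h_i]$. It is a union of intervals of total length $1$, and the two ends of each gap belong to one block. Thus $\gamma(E)$ is a turn starting at $\gamma(i)$.

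Say that a region is born when its slot is created. Lemma~\ref{lem:path} shows that the following regions of $M$ are also regions of $\widetilde M$.
\begin{itemize}
\item Those born after $j+1$.
\item Those born in $(i+1,j)$. Their levels exceed $h_j$, so they are contained in $(i+1,j)$, where $\widetilde H=H+1$.
\item The root region and those born before $i$, provided that they do not meet $E$. Their levels not yet reached at time $i$ are below $h_i-1$, and both paths first reach these at the same times.
\end{itemize}

Every other region meets $E$, or is born in window $i$, or is born in window $j$. In the first two cases its loop is the second turn of a chain starting at $\gamma(i)$.

In the third case we may assume $i<j$. By \eqref{eq:heights}, the last upcrossing of level $h_j$ before time $j$ takes place in window $i$. So the point $j$ belongs to a region born in window $i$. Window $i$, that region, window $j$ and the region under consideration give a chain of four turns.

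Let $K$ be the union of $\{\gamma(i)\}$ and of the filled loops of all regions of $M$ that are not regions of $\widetilde M$. We have shown that $\diam K\le2\Delta_i$. A block all of whose adjacent regions are unchanged is itself unchanged. Hence the two gluings coincide outside $K$, and Lemma~\ref{lem:surgery}(i) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flip}]
Put $f(T)=\E[b\mid T]$. Given $T$, the windows are independent. The Efron--Stein inequality, Lemma~\ref{lem:local} with $i=j$, and Proposition~\ref{prop:moment} give
\[
\E\Var(b\mid T)\le8\,\E\sum_i\Delta_i^4\preccurlyeq\sigma_n^2/n .
\]
Thus $\Var f\ge\sigma_n^2/2$ for large $n$.

Given a flip $T\to\widetilde T$ of type $(i,j)$, couple the two conditional laws by using the same jumps outside the windows $i$ and $j$. By Lemma~\ref{lem:local},
\[
|f(T)-f(\widetilde T)|^2\le16\,\E[\Delta_i^4\mid T].
\]
Summing over oriented flips, we obtain
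\[
\mathcal E(f)\le\frac{16}{n-2}\,\E\sum_im_i\Delta_i^4\preccurlyeq\frac{\sigma_n^2}{n^2}.
\qedhere
\]
\end{proof}

\subsection{Factorizations}
We now work in model (F). A Hurwitz move displaces a label by about $1/n$ only, so we need to bound derivatives of $b$.

\begin{lemma}\label{lem:gradient}
We have $\E\sum_j|P''(c_j)|^{-2}\preccurlyeq\sigma_n^2/n$, where the sum is over all critical points.
\end{lemma}

\begin{proof}
Suppose that $|t_j-\omega_s|\le1/10$. Let $V$ be the piece over $\overline{D_s}$ containing $c_j$, and let $S=\{i:c_i\in V\}$. Let $\delta_1\le\delta_2\le\delta_3$ be the three smallest terms of the list formed by the distances $|t_i-t_j|$, $i\in S\setminus\{j\}$, and by three copies of $1/8$.

For $r\le1/8$, let $W_r\subset V$ be the component of $P^{-1}(D(t_j,r))$ containing $c_j$. On each of the intervals $(0,\delta_1)$, $(\delta_1,\delta_2)$ and $(\delta_2,\delta_3)$, the degree $d$ of $W_r$ is constant, and it is at most $2$, $3$ and $4$ respectively. For $r<r'$ in one such interval, $W_{r'}\setminus\overline{W_r}$ is a $d$-fold cover of a round annulus. Gr\"otzsch's inequality gives $\cp W_r\le(r/r')^{1/d}\cp W_{r'}$.

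Since $(\cp W_r)^2/r\to2/|P''(c_j)|$ as $r\to0$, we get
\[
\frac2{|P''(c_j)|}\le\frac{(\cp V)^2}{\delta_1}
\Big(\frac{\delta_1}{\delta_2}\Big)^{2/3}\Big(\frac{\delta_2}{\delta_3}\Big)^{1/2}.
\]
Therefore $|P''(c_j)|^{-2}\le(\cp V)^4(\delta_1\delta_2\delta_3)^{-2/3}$.

Fix $s$ and $S$. Sum $(\cp V)^4$ over those $P\in\mathcal P_{\mathbf k}(t)$ which have a piece $V$ over $\overline{D_s}$ whose critical points are indexed by $S$. By Lemma~\ref{lem:surgery}(ii), this sum does not depend on the positions of $(t_i)_{i\in S}$ in $D_s$. We may therefore average $(\delta_1\delta_2\delta_3)^{-2/3}$ separately, over independent uniform positions on the arc of the unit circle inside $D_s$. This average is at most $C|S|^3$, because $|x|^{-2/3}$ is locally integrable.

Summing over $j\in S$, over $S$ and over $s$ gives
\[
\E\sum_j|P''(c_j)|^{-2}\le C\,\E\sum_V(\deg V)^4(\diam V)^4 ,
\]
and Proposition~\ref{prop:moment} concludes.
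\end{proof}

For $f$ on $\mathfrak M_n$, let $\Var_kf$ be its variance on the $k$-class of $F$, and put
\[
\mathcal D(f)=\sum_{k=1}^{n-2}\E\Var_kf=(n-2)\,\mathcal E(f).
\]

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:hur}]
Write $b=b_F(\theta)$, where $\theta$ is uniform on the simplex $0=\theta_0<\theta_1<\dots<\theta_{n-1}<1$. Put $f(F)=\E[b\mid F]$. By \eqref{eq:derivative} and Lemma~\ref{lem:gradient},
\[
\E|\nabla_\theta b|^2\preccurlyeq\sigma_n^2/n .
\]
Extend $b_F$ symmetrically to the unit cube, and apply the Poincar\'e inequality there. We get $\E\Var(b\mid F)\le\pi^{-2}\E|\nabla_\theta b|^2$. Hence $\Var f\ge\sigma_n^2/2$ for large $n$.

Fix $k\le n-2$. We claim that, as $\theta_k\uparrow\theta_{k+1}$, the value $b_F(\theta)$ has a limit $b^*$ which is the same throughout the $k$-class of $F$. Indeed, a Hurwitz move is realized by exchanging $t_k$ and $t_{k+1}$. So the polynomials concerned differ by a bounded number of motions of one critical value inside a small disc, of radius $\varepsilon$ say. The components above this disc have capacity at most $\varepsilon^{1/n}$. By Lemma~\ref{lem:surgery}, the values of $b$ differ by $O(\varepsilon^{2/n})$, which proves the claim.

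Bound $|b_F(\theta)-b^*|$ by the integral of $|\partial b_F/\partial\theta_k|$ from $\theta_k$ to $\theta_{k+1}$. Average over $\theta_k\in(\theta_{k-1},\theta_{k+1})$, and then over the other labels. Since $\E(\theta_k-\theta_{k-1})^2\le2/n^2$, we find
\[
|f(F)-\E_\theta b^*|^2
\le\Big(\E_\theta\Big[(\theta_k-\theta_{k-1})\Big|\frac{\partial b_F}{\partial\theta_k}\Big|\Big]\Big)^2
\le\frac2{n^2}\,\E_\theta\Big|\frac{\partial b_F}{\partial\theta_k}\Big|^2 .
\]
The number $\E_\theta b^*$ is constant on $k$-classes. Thus $\mathcal D(f)\le2n^{-2}\E|\nabla_\theta b|^2$, and $\mathcal E(f)\preccurlyeq\sigma_n^2/n^4$.
\end{proof}

\section{The upper bound}

Let $\mathcal M_n$ be the space of simple majors whose chords are numbered $1,\dots,n-1$ in an arbitrary order, with the law of model (F). It is a finite cover of the set of points of $(\R/\Z)^{n-1}$ with distinct coordinates. A function on $\mathcal M_n$ is \emph{symmetric} if it does not depend on the numbering.

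Erase chord $j$ and collapse the other chords. The two regions adjacent to chord $j$ become a circle of length $2$, of which it was a diameter. Let $U_j^s$ move both ends of this diameter forward by $s$. This measure-preserving flow has period $1$, adds $s$ to $\theta_j$, and fixes the other chords.

Write $f\circ U_j^s=e^{2\pi\ii sN_j}f$, where $N_j$ is self-adjoint on $L^2(\mathcal M_n)$. Let $\mathcal H^1$ be the intersection of the domains of the $N_j$, and set
\[
\Q(f)=\sum_{j=1}^{n-1}\langle f,|N_j|f\rangle .
\]
Concretely, the $j$-th term is the average over the orbits of $U_j$ of $\sum_m|m|\,|\widehat f(m)|^2$, where $\widehat f(m)$ are the Fourier coefficients along the orbit.

\begin{proposition}\label{prop:poincare}
Every symmetric $f\in\mathcal H^1$ satisfies $\Var f\le Cn\,\Q(f)$.
\end{proposition}

This is the combination of Lemmas~\ref{lem:history} and~\ref{lem:coalescent} below.

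\subsection{Nested rotations}
Collapsing the chord with the largest number splits a major into two smaller majors $M^1$ and $M^2$, with origins at the collapsed chord. Record the unordered pair $\{S_1,S_2\}$ of their sets of chord numbers, and repeat inside each of them. We call the complete record the \emph{history} $\mathsf h$.

\begin{lemma}\label{lem:history}
Every $f\in\mathcal H^1$ satisfies $\E\Var(f\mid\mathsf h)\le n\,\Q(f)$.
\end{lemma}

\begin{proof}
Let $R^s$ translate the whole major by $s$. This flow has period $n$ and commutes with every $U_j$. Decompose $f=\sum_{\kappa\in\frac1n\Z}f_\kappa$, where $f_\kappa\circ R^s=e^{2\pi\ii\kappa s}f_\kappa$. Then $f_\kappa\in\mathcal H^1$ and $\Q(f)=\sum_\kappa\Q(f_\kappa)$.

In local coordinates, $R^s$ adds $s$ to all the labels. Testing against smooth compactly supported functions therefore gives $\sum_jN_jf_\kappa=\kappa f_\kappa$. Hence $|\kappa|\,\|f_\kappa\|^2\le\Q(f_\kappa)$, and
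\begin{equation}\label{eq:rotation}
\|f-f_0\|^2\le n\big(\Q(f)-\Q(f_0)\big).
\end{equation}

We now use induction on $n$, the case $n=1$ being trivial. Given $\{S_1,S_2\}$, the majors $M^1$ and $M^2$ are independent and follow model (F) in their respective degrees. The invariant function $f_0$ is a function of this pair. For $j\in S_a$, the flow $U_j$ is the corresponding flow on $M^a$.

Variance is subadditive over independent coordinates. Applying the induction hypothesis in each of the two coordinates, we get $\E\Var(f_0\mid\mathsf h)\le n\,\Q(f_0)$. Since $\mathsf h$ is translation invariant,
\[
\E\Var(f\mid\mathsf h)=\|f-f_0\|^2+\E\Var(f_0\mid\mathsf h).
\]
It remains to use \eqref{eq:rotation}.
\end{proof}

\subsection{The additive coalescent}
We next show that the history captures at most a fixed fraction of the variance of a symmetric function.

Take a uniform spanning tree on $\{1,\dots,n\}$, with its edges in a uniform order. Replace each vertex by an oriented circle of length $1$. Replace the $k$-th edge by a contact $e_k$ between independent uniform points of its two circles. Travel along the circles from a uniform starting point, changing circle at each contact. The pairs of times at which the contacts are visited form a numbered major. By the branching description in Section~\ref{ssec:models}, it follows model (F).

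Let $\F_k=\sigma(e_1,\dots,e_k)$, and let $\Pi_k$ be the partition of the circles into the components created by $e_1,\dots,e_k$. The sequence $\Pi=(\Pi_k)$ is the additive coalescent; see \cite{Pit}. It determines $\mathsf h$. Given $\F_k$, the law of its future depends only on $\Pi_k$.

We use the following theorem of \cite{ALOV}. If $B$ is a uniform basis of a matroid of rank $r$, and $e$ is a uniform element of $B$, then every function $g$ satisfies
\begin{equation}\label{eq:matroid}
\Var g(B)\le r\,\E\Var\big(g(B)\mid B\setminus\{e\}\big).
\end{equation}
It applies to our contacts: discretizing their positions gives a graphic matroid with parallel edges, and the inequality passes to the limit in $L^2$.

Correlation bounds of the next kind appear in the work of \cite{LLO} on path complexes. In our case a direct computation suffices.

\begin{lemma}\label{lem:decay}
Let $i<l\le n-1$, and let $Z\in L^2$ be a real function of $e_1,\dots,e_i$ and $\Pi_l$. Put $v_k=\|\E[Z\mid\F_k]-\E[Z\mid\F_{k-1}]\|^2$. Then $(n-k)^2v_k$ is nondecreasing for $i<k\le l$.
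\end{lemma}

\begin{proof}
Let $i<k<l$ and condition on $\F_{k-1}$. Denote the sizes of the parts of $\Pi_{k-1}$ by $np_x$. The remaining $r=n-k$ contacts form a uniformly ordered spanning tree on the parts, with edge weights $p_xp_y$.

By the weighted Cayley formula, the edge $xy$ is present with probability $p_x+p_y$, and disjoint edges are independent. The edges $xy$ and $xz$ are both present with probability $p_x(p_x+p_y+p_z)$, so their covariance is $-p_yp_z$.

Let $\varphi$ be a function of an edge, and let $\varphi_1,\dots,\varphi_r$ be its values on the successive edges of the tree. Assume that $\E\varphi_1=0$. Since the number of edges is constant,
\begin{equation}\label{eq:linear}
\Var\Big(\sum_{a=1}^r\varphi_a\Big)=\sum_{\{xy,\,xz\}}p_yp_z\big(\varphi(xy)-\varphi(xz)\big)^2 .
\end{equation}

The partition $\Pi_{k+1}$ determines $\varphi_1+\varphi_2$ unless it merges three parts $x,y,z$. With $p=p_x+p_y+p_z$, this happens with probability $p^2/\binom r2$. The missing edge of the triangle is then $yz$ with probability $p_x/p$. It follows that \eqref{eq:linear} equals $\binom r2\E\Var(\varphi_1+\varphi_2\mid\Pi_{k+1})$.

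The left side of \eqref{eq:linear} is also $r\,\E\varphi_1^2+r(r-1)\,\E\varphi_1\varphi_2$. By exchangeability,
\begin{align*}
4\,\|\E[\varphi_1\mid\Pi_{k+1}]\|^2
&=\E(\varphi_1+\varphi_2)^2-\E\Var(\varphi_1+\varphi_2\mid\Pi_{k+1})\\
&=\frac{2(r-2)}{r-1}\,\E\varphi_1^2 .
\end{align*}
Thus the squared maximal correlation of $\Pi_k$ and $\Pi_{k+1}$, given $\F_{k-1}$, is $\frac{r-2}{2(r-1)}$.

Apply this to $\E[Z\mid\F_{k+1}]$, which is conditionally a function of $\Pi_{k+1}$. We get $v_k\le\frac{r-2}{2(r-1)}(v_k+v_{k+1})$. Hence $v_k\le\frac{r-2}r\,v_{k+1}\le\big(\frac{r-1}r\big)^2v_{k+1}$.
\end{proof}

\begin{lemma}\label{lem:coalescent}
Every symmetric $f\in L^2(\mathcal M_n)$ satisfies $\Var f\le C\,\E\Var(f\mid\mathsf h)$.
\end{lemma}

\begin{proof}
The component $f-f_0$ contributes $\|f-f_0\|^2$ to both variances. So we may assume that $f$ is real and translation invariant. It is then a symmetric function of the contacts. Put
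\[
Y_k=\E[f\mid\F_k],\qquad \xi_k=Y_k-\E[Y_k\mid\F_{k-1},\Pi_k].
\]
It is convenient to count from the end. Set $d(n-k)=\|Y_k-Y_{k-1}\|^2$ and $A(n-k)=\|\xi_k\|^2$, and extend both by zero. Write $d[x,y)=\sum_{x\le r<y}d(r)$.

Given $\Pi$, the contacts are independent, each being uniform between the two parts which it merges. So the $\xi_k$ are orthogonal to all functions of $\Pi$. They are mutually orthogonal, and $\langle f,\xi_k\rangle=\|\xi_k\|^2$. By Bessel's inequality,
\begin{equation}\label{eq:bessel}
\sum_sA(s)\le\E\Var(f\mid\Pi)\le\E\Var(f\mid\mathsf h).
\end{equation}

Given $\F_i$ and $\Pi_l$, the contacts $e_{i+1},\dots,e_l$ form a uniformly ordered uniform basis of a minor of rank $l-i$. The function $Y_l$ is symmetric in them. By \eqref{eq:matroid},
\begin{equation}\label{eq:exchange}
\|Y_l-\E[Y_l\mid\F_i,\Pi_l]\|^2\le(l-i)\,A(n-l).
\end{equation}

Let $K=512$. Taking $l=n-1$ and $i=\max(n-K,0)$ gives $d[1,K)\le KA(1)$.

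Next let $s\ge1$ with $Ks<n$. Take $l=n-s$, $i=\max(n-2Ks,0)$ and $Z=\E[Y_l\mid\F_i,\Pi_l]$. With the notation of Lemma~\ref{lem:decay},
\[
\sum_{i<k\le l}v_k=\E\Var(Z\mid\F_i)\le d[s,2Ks).
\]
By that lemma, each $v_k$ with $Ks\le n-k<2Ks$ is at most $4/K^2$ times each of the $s$ terms with $s\le n-k<2s$. So the former add up to at most $\frac4K\,d[s,2Ks)$. Writing $Y_l=Z+(Y_l-Z)$ and using \eqref{eq:exchange}, we obtain
\[
d[Ks,2Ks)\le\frac8K\,d[s,2Ks)+4Ks\,A(s).
\]
This also holds, trivially, when $Ks\ge n$.

Divide by $s$ and sum over $s\ge1$. On the left, each $d(r)$ with $r\ge K$ receives a weight of at least $1/2$. On the right, each $d(r)$ receives at most $\frac8K(1+\log2K)\le1/4$. As $\Var f=\sum_rd(r)$, we conclude that
\[
\tfrac14\Var f\le\tfrac12\,d[1,K)+4K\sum_sA(s)\le5K\sum_sA(s).
\]
The lemma follows from \eqref{eq:bessel}.
\end{proof}

\subsection{Back to the Hurwitz walk}
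Suppose that a function $v$ on $\R/\Z$ has total variation at most $B$ and Lipschitz constant at most $B/\varepsilon$, with $\varepsilon\le1/2$. Then $|\widehat v(m)|\le B/|m|$ and $\sum m^2|\widehat v(m)|^2\le B^2/\varepsilon$. Splitting the sum at $|m|=1/\varepsilon$ gives
\begin{equation}\label{eq:bv}
\sum_m|m|\,|\widehat v(m)|^2\le CB^2\log(1/\varepsilon).
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:hur}]
Let $f$ be a centred real function on $\mathfrak M_n$, viewed as a symmetric function on $\mathcal M_n$. It jumps when two labels cross or when a label crosses $0$, so we first interpolate.

Put $\theta_0=0$ and $\varepsilon=n^{-10}$. Let $\delta\le\delta'$ be the two smallest circular distances among $\theta_0,\dots,\theta_{n-1}$. If the closest pair consists of the labels of the factors $k$ and $k+1$, let $f^*$ be the mean of $f$ on the $k$-class. If it is $\{\theta_0,\theta_j\}$, let $f^*$ be the mean of the two values of $f$ just before and just after $U_j$ carries $\theta_j$ through $0$. Define
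\[
\widetilde f=\chi(\delta'/\varepsilon)\big(f+(1-\delta/\varepsilon)_+(f^*-f)\big),
\qquad \chi(x)=\min\big(1,(x-2)_+\big).
\]

This function is symmetric, and it is continuous along the orbits of each $U_j$. Indeed, at a crossing both one-sided limits equal $\chi(\delta'/\varepsilon)f^*$, and when the closest pair changes the coefficient of $f^*$ vanishes. Thus $\widetilde f\in\mathcal H^1$. Since the factorization is independent of the labels, $\|\widetilde f-f\|^2\le Cn^2\varepsilon\|f\|^2$.

Fix $j$ and condition on the other labels. As $\theta_j$ runs over $(0,1)$, the orbit visits factorizations $F_1,\dots,F_{n-1}$. Each of them is uniform, and $F_{k+1}$ lies in the $k$-class of $F_k$. Let $J_k$ be the oscillation of $f$ on this class, and let $J=\sum_kJ_k$. Then $\E J_k^2\le6\,\E\Var_kf$, so $\E J^2\le6n\,\mathcal D(f)$. The jump at $\theta_j=0$ is $|f(F_{n-1})-f(F_1)|\le J$.

Suppose first that the other labels, including $\theta_0$, are pairwise more than $6\varepsilon$ apart. Then $\chi=1$ along the whole orbit, and \eqref{eq:bv} applies to $\widetilde f$ with $B=CJ$.

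The other case has probability at most $Cn^2\varepsilon$. Let $\mu$ be the maximum of $|f|$ over the $O(n)$ factorizations entering the definition of $\widetilde f$ on the orbit. Its conditional second moment is at most $Cn\|f\|^2$. The derivative of $\widetilde f$ is at most $C\mu/\varepsilon$, and it vanishes unless $\theta_j$ is within $3\varepsilon$ of another label. So \eqref{eq:bv} applies with $B=Cn\mu$.

Summing over $j$, we find
\[
\Q(\widetilde f)\le Cn\log n\,\big(n\,\mathcal D(f)+n^5\varepsilon\|f\|^2\big).
\]
Proposition~\ref{prop:poincare} now gives
\[
\|f\|^2\le Cn^3\log n\;\mathcal D(f)+Cn^{-3}\log n\,\|f\|^2 .
\]
For large $n$ the last term can be absorbed. Since $\mathcal D(f)=(n-2)\,\mathcal E(f)$, the proof is complete.
\end{proof}

\end{document}
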